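\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[Lemma]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Xn}{\langle X,\nu\rangle}

\title[Finite index and ends in half-spaces]{Minimal hypersurfaces of finite index with ends in half-spaces of $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\delta$-index of a two-sided minimal hypersurface $M$ in $\R^{n+1}$ is the index of the operator $\Delta+\delta|A|^2$; for $\delta=1$ it is the Morse index. We prove, for every $n\geq3$ and every $\delta>(n-2)/n$, that a complete $M$ has finite total curvature if and only if its $\delta$-index is finite and each of its ends lies in a half-space. No properness, embeddedness or volume growth is assumed. The proof rests on a one-sided curvature estimate, which holds exactly for $\delta>(n-2)/n$. In high dimensions, results of this kind were obtained by Colding and Minicozzi for $\delta=1$, under the hypotheses that the immersion is proper and that its height is controlled from both sides.
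\end{abstract}

\maketitle

\section{Introduction}

Let $X:M^n\to\R^{n+1}$ be a two-sided minimal immersion with second fundamental form $A$. Given $\delta>0$, consider the quadratic form
\[
Q_\delta(\varphi)=\int_M|\nabla\varphi|^2-\delta|A|^2\varphi^2,\qquad \varphi\in C_c^\infty(M).
\]
The {\em $\delta$-index} of $M$ is the supremum of the dimensions of the subspaces on which $Q_\delta$ is negative definite. An open subset of $M$ is {\em $\delta$-stable} if $Q_\delta\geq0$ on the functions supported in it. For $\delta=1$ these are the Morse index and the stability of the area functional, and both conditions become weaker as $\delta$ decreases. We say that $M$ has {\em finite total curvature} if $\int_M|A|^n<\infty$.

The simplest non-flat example of finite total curvature is the catenoid. For $n\geq3$ it lies between two parallel hyperplanes, so the half-space theorem of D. Hoffman and W. Meeks \cite{HM} does not extend beyond $\R^3$. L.-F. Tam and D. Zhou \cite{TZ} showed that the catenoid has Morse index one and is $\frac{n-2}{n}$-stable. There are also much wilder examples in a slab. For instance, the product of the surface of L. Jorge and F. Xavier \cite{JX} with $\R^{n-2}$ is complete and not proper.

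D. Fischer-Colbrie \cite{FC} and R. Gulliver \cite{Gu} proved that a complete two-sided minimal surface in $\R^3$ has finite Morse index if and only if it has finite total curvature. J. Tysk \cite{Ty} extended this to $n\leq6$ assuming Euclidean volume growth. The growth assumption was removed by O. Chodosh and C. Li \cite{CL} for $n=3$, by Chodosh, Li, P. Minter and D. Stryker \cite{CLMS} for $n=4$, and through the work of L. Mazet \cite{Ma} for $n=5$. The stable Bernstein problem for $n=6$ was solved by H. Hong, H. Li and G. Wang \cite{HLW2}. Very recently, M. Ranieri \cite{Ra} showed for $n=3,4$ that finite $\delta$-index is equivalent to finite total curvature when $\delta>(\frac{n-1}{n})^2$. In those two dimensions he also reached the catenoid threshold in the $\delta$-stable Bernstein problem.

For $n\geq7$ the equivalence is false. The smooth hypersurfaces which foliate the complement of the Simons cone \cite{BDG,HS} are stable and have infinite total curvature. Thus an additional condition at infinity is needed.

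The known conditions which work in all dimensions lead to a bound for the area. The sheeting theorems of R. Schoen and L. Simon \cite{SS} and of C. Bellettini \cite{Be}, extended to $\delta>\frac{n-2}{n}$ by Hong, Li and Wang \cite{HLW1}, apply to hypersurfaces of Euclidean volume growth with a flat tangent cone at infinity. T. Colding and W. Minicozzi \cite{CM26} discovered that a {\em proper} minimal hypersurface satisfying $|x_{n+1}|\leq|x|^\alpha$ near infinity, with $\alpha<1$, has Euclidean volume growth. They deduced that it is a hyperplane if it is stable and two-sided, and they also treated hypersurfaces with compact boundary. Half-space theorems in $\R^4$ under topological hypotheses can be found in the work of S. Aryan and A. McWeeney \cite{AM}.

This approach is not available for a hypersurface which is only complete and contained in a half-space. Without properness the area inside a Euclidean ball may be infinite. Even for proper hypersurfaces, the one-sided doubling estimate in \cite{CM26} only controls regions of decreasing height. We show that a bound from one side is nevertheless enough, and this gives a form of the theorem of Fischer-Colbrie and Gulliver which is valid in every dimension. We say that {\em the ends of $M$ lie in half-spaces} if there is a compact subset of $M$ such that each unbounded component of its complement is mapped into a half-space. The half-space may depend on the component.

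\begin{Theorem}\label{main}
Let $n\geq3$ and $\delta>\frac{n-2}{n}$, and let $X:M^n\to\R^{n+1}$ be a complete, connected, two-sided minimal immersion. The following are equivalent:
\begin{enumerate}[(a)]
\item $M$ has finite total curvature;
\item $M$ has finite $\delta$-index and its ends lie in half-spaces.
\end{enumerate}
Moreover, if $M$ has finite $\delta$-index and $X(M)$ lies in a half-space, then $X$ is proper and $X(M)$ lies in a slab. If in addition $M$ is $\delta$-stable, then $X(M)$ is a hyperplane.
\end{Theorem}

The main step is a local estimate, analogous to the one-sided curvature estimate of Colding and Minicozzi for embedded disks in $\R^3$ \cite{CM04}. Here and below $B(o,R)$ is an {\em intrinsic} open ball.

\begin{Theorem}\label{onesided}
For $n\geq3$ and $\delta>\frac{n-2}{n}$ there are $\epsilon,C>0$ with the following property. Let $B(o,R)$ be a $\delta$-stable ball with compact closure in a two-sided immersed minimal hypersurface of $\R^{n+1}$. If $x_{n+1}\geq0$ on $B(o,R)$ and $x_{n+1}(o)\leq\epsilon R$, then
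\[
R\,|\nabla x_{n+1}|+R^2|A|\leq C\,x_{n+1}(o)\quad\text{on } B(o,\epsilon R).
\]
\end{Theorem}

The catenoid shows that Theorem \ref{onesided} and the last assertion of Theorem \ref{main} fail for $\delta=\frac{n-2}{n}$, so for them the range of $\delta$ is optimal. We do not decide whether (a) and (b) remain equivalent at this endpoint.

The proof measures flatness by capacity instead of area. Near a point where $M$ almost touches a hyperplane from one side, a Rellich--Pohozaev identity shows that a flat disk in $M$ has almost Euclidean capacity. The error term in this identity can be controlled when $\delta>\frac{n-2}{n}$. The capacitary potential then singles out one sheet of $M$, and an iteration of De Giorgi type shows that nothing else is attached to that sheet.

The paper is organized in the following way. Section \ref{back} collects the facts about minimal hypersurfaces and harmonic functions that we use. In Section \ref{sec:lemma} we prove that flatness propagates from a unit ball to arbitrarily large balls. The two theorems are proved in Section \ref{sec:proof}.

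\section{Background}\label{back}

From now on $n\geq3$ and $\delta>\frac{n-2}{n}$ are fixed. We put $\kappa=\frac{n}{n-2}$ and choose an exponent $p$ such that
\begin{equation}\label{p}
\frac{2(n-2)}{n-1}<p<2\qquad\text{and}\qquad \delta':=\frac{p(n-1)}{2n}<\delta .
\end{equation}
This is possible because $\delta>\frac{n-2}{n}$. The first condition gives
\begin{equation}\label{exponents}
1<p<2<4-p<p\kappa .
\end{equation}
Unless stated otherwise, $C$ denotes a constant depending only on $n$ and $\delta$.

\subsection{Minimal Hypersurfaces}

Let $X:M\to\R^{n+1}$ be a minimal immersion, not necessarily complete, with unit normal $\nu$. We write $r=|X|$ and $h=x_{n+1}\circ X$. The tangential part of $X$ is $X^\top$, the volume of a set $S$ is $|S|$, and $\omega_n$ is the volume of the unit ball of $\R^n$. The sign of $A$ is chosen so that $\nabla^2X=A\,\nu$. Then $h$ is harmonic, and
\[
\nabla X^\top=\operatorname{Id}+\Xn A,\qquad \operatorname{Ric}=-A^2\geq-\tfrac{n-1}{n}|A|^2 .
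\]
For a radial function we have
\begin{equation}\label{radial}
\Delta\psi(r)=\psi''+\frac{n-1}{r}\psi'-\Big(\psi''-\frac{\psi'}{r}\Big)\frac{\Xn^2}{r^2}.
\end{equation}
In particular $r^{2-n}$ is superharmonic.

\begin{Theorem}[Sobolev Inequality \cite{MS}]\label{sobolev}
Every compactly supported $\varphi\in H^1(M)$ satisfies
\[
\Big(\int_M|\varphi|^{2\kappa}\Big)^{1/\kappa}\leq C(n)\int_M|\nabla\varphi|^2 .
\]
\end{Theorem}

The same functions satisfy the Hardy inequality (see \cite{Ca})
\begin{equation}\label{hardy}
\int_M\frac{\varphi^2}{r^2}\leq\frac{4}{(n-2)^2}\int_M|\nabla\varphi|^2 .
\end{equation}
To see this, multiply the inequality $\dv\big(X^\top/(r^2+\sigma)\big)\geq(n-2)/(r^2+\sigma)$ by $\varphi^2$, integrate by parts and let $\sigma\to0$.

The next result is needed only for the implication (a)$\Rightarrow$(b); see also \cite{Ty} and \cite[Appendix A]{CG}.

\begin{Theorem}[Anderson \cite{An}, Schoen \cite{Sc}]\label{anderson}
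Outside a compact set, a complete connected minimal hypersurface of finite total curvature in $\R^{n+1}$, $n\geq3$, is a finite union of graphs of bounded functions over exterior domains in hyperplanes.
\end{Theorem}

\subsection{Harmonic Functions}

Since $p<2$ and we have no volume bounds, the Dirichlet energy does not control the $L^p$ norm of a gradient. The following lemma will be our substitute. It does not use stability.

\begin{Lemma}\label{caccioppoli}
Let $D\subset M$ be a smooth compact domain and let $v\in H^1(D)\cap C^0(D)$ be harmonic in its interior, with $|v|\leq1$. Let $\zeta$ be a Lipschitz function on $D$ such that $v\zeta=0$ on $\partial D$. Then, for every $K>0$,
\[
\int_{\{v\neq0\}}\zeta^2|v|^{p-2}|\nabla v|^2+\int_{D\cap\{r\leq K\}}\zeta^2\Big(\frac{|v|^p}{K^2}+\frac{|\nabla v|^p}{K^{2-p}}\Big)\leq C\int_D|\nabla\zeta|^2 .
\]
\end{Lemma}

\begin{proof}
For $\sigma>0$ let $w=(v^2+\sigma)^{(p-2)/2}$, so that $v^2w\leq1$. Testing $\Delta v=0$ with $\zeta^2vw\in H^1_0(D)$ gives
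\[
(p-1)\int_D\zeta^2w|\nabla v|^2\leq2\int_D|\zeta|\sqrt w\,|\nabla v||\nabla\zeta| .
\]
Hence $\int\zeta^2w|\nabla v|^2\leq C\int|\nabla\zeta|^2$. The function $\zeta v\sqrt w\in H^1_0(D)$ has gradient of length at most $|\zeta|\sqrt w\,|\nabla v|+|\nabla\zeta|$, so \eqref{hardy} yields $\int\zeta^2v^2w/r^2\leq C\int|\nabla\zeta|^2$. Letting $\sigma\to0$ we obtain the bounds for the first two terms. For the third one, note that $\nabla v=0$ almost everywhere on $\{v=0\}$, and elsewhere apply H\"older's inequality to
\begin{equation}\label{split}
|\nabla v|^p=\big(|v|^{p-2}|\nabla v|^2\big)^{p/2}\big(|v|^p\big)^{1-p/2}. \qedhere
\end{equation}
\end{proof}

The idea of combining Bochner's formula with stability is due to R. Schoen and S.-T. Yau \cite{SY}. For its use with the catenoid exponent see X. Cheng and D. Zhou \cite{CZ}.

\begin{Lemma}\label{bochner}
Let $v$ be harmonic on a $\delta$-stable open set $O\subset M$, and let $\varphi$ be Lipschitz with compact support in $O$. Then
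\[
\int_O|A|^2|\nabla v|^p\varphi^2+\Big(\int_O|\nabla v|^{p\kappa}|\varphi|^{2\kappa}\Big)^{1/\kappa}\leq C\int_O|\nabla v|^p|\nabla\varphi|^2 .
\]
\end{Lemma}

\begin{proof}
Let $N=(|\nabla v|^2+\sigma)^{1/2}$. As $\nabla^2v$ is trace-free, $|\nabla N|^2\leq\frac{n-1}{n}|\nabla^2v|^2$. Bochner's formula then gives
\[
N\Delta N\geq\tfrac{1}{n-1}|\nabla N|^2-\tfrac{n-1}{n}|A|^2N^2 .
\]
By \eqref{p} we have $\frac p2-1+\frac1{n-1}>0$, so $F=N^{p/2}$ satisfies $\Delta F\geq-\delta'|A|^2F$. Therefore
\[
\int|\nabla(\varphi F)|^2=\int F^2|\nabla\varphi|^2-\int\varphi^2F\Delta F\leq\int F^2|\nabla\varphi|^2+\frac{\delta'}{\delta}\int|\nabla(\varphi F)|^2 .
\]
The last term can be absorbed because $\delta'<\delta$. Now apply $\delta$-stability and Theorem \ref{sobolev} to $\varphi F$, and let $\sigma\to0$.
\end{proof}

\subsection{Volume and Regularity}

We will use the standard local description of a minimal hypersurface with bounded curvature. If $B(o,1)$ has compact closure and $|A|\leq1$ on it, then a neighbourhood of $o$ is a graph over a ball of radius $c(n)$ in $T_oM$, with bounds depending only on $n$ for each of its derivatives.

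The monotonicity formula holds for intrinsic balls. Indeed, $\dv(X-X(o))^\top=n$ and $|X-X(o)|\leq\dist(o,\cdot)$, so $n|B(o,s)|\leq s\frac{d}{ds}|B(o,s)|$. Thus, as long as the balls have compact closure,
\begin{equation}\label{mono}
s\longmapsto\frac{|B(o,s)|}{\omega_ns^n}\quad\text{is non-decreasing and at least }1 .
\end{equation}
In particular, if $M$ is complete then every unbounded component of the complement of a compact set has infinite volume.

We also need an intrinsic version of Allard's theorem for smooth hypersurfaces. The proof is the point selection argument of B. White \cite{Wh}.

\begin{Lemma}\label{allard}
Let $B(o_j,R_j)$ be balls with compact closure in minimal hypersurfaces $M_j$, with $R_j\to\infty$. Suppose that $|B(o_j,S)|\to\omega_nS^n$ for every large $S$. Then $\sup_{B(o_j,R)}|A|\to0$ for every $R>0$.
\end{Lemma}

\begin{proof}
Otherwise, along a subsequence, $|A|\geq c>0$ somewhere in $B(o_j,R)$. Let $x_j$ maximize $(2R-\dist(o_j,x))|A|(x)$ on $B(o_j,2R)$ and put $\lambda_j=|A|(x_j)$. Then $\lambda_j\geq c/2$, and $|A|\leq2\lambda_j$ on $B(x_j,cR/(2\lambda_j))$. After dilating by $\lambda_j$, a subsequence converges smoothly near $x_j$ to a minimal graph with $|A|=1$ at the base point $x$.

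For fixed $s$ and large $S$, \eqref{mono} gives
\[
1\leq\frac{|B(x_j,s/\lambda_j)|}{\omega_n(s/\lambda_j)^n}\leq\frac{|B(o_j,S+2R)|}{\omega_nS^n}.
\]
Letting $j\to\infty$ and then $S\to\infty$, we find that $|B(x,s)|=\omega_ns^n$ in the limit, for all small $s$. This contradicts the expansion
\[
|B(x,s)|=\omega_ns^n\Big(1+\frac{|A|^2(x)}{6(n+2)}s^2+o(s^2)\Big). \qedhere
\]
\end{proof}

\section{The Propagation Lemma}\label{sec:lemma}

The aim of this section is to show that a flat ball extends to a much larger one when the hypersurface lies almost on one side of it. We first prove that a $\delta$-stable ball cannot be almost disconnected. For a locally Lipschitz function $\eta:B(o,s)\to[0,1]$ define
\[
\E(\eta,s)=\int_{B(o,s)}|\nabla\eta|^2+\big|\{0<\eta<1\}\cap B(o,s)\big| .
\]
It is essential that the constants below do not depend on the volume of the ball. The iteration is modelled on De Giorgi's, which Bellettini \cite{Be} applied to the tilt of a stable hypersurface. Here we change the function at each step, by harmonic replacement.

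\begin{Lemma}\label{gap}
There is $\epsilon_0=\epsilon_0(n,\delta)>0$ with the following property. Let $B(o,2)$ be $\delta$-stable with compact closure, and let $\eta:B(o,2)\to[0,1]$ be locally Lipschitz with $\E(\eta,2)\leq\epsilon_0$. Then, for $a=0$ or for $a=1$,
\[
\int_{B(o,1)}|\eta-a|\leq C\,\E(\eta,2).
\]
\end{Lemma}

\begin{proof}
We may assume $X(o)=0$, so that $r\leq2$ on $B(o,2)$. Let $1\leq s'<s\leq2$, let $\eta:B(o,s)\to[0,1]$ be locally Lipschitz, and write $\E=\E(\eta,s)$ and $\ell=(s-s')/3$. We shall construct a locally Lipschitz function $\eta':B(o,s')\to[0,1]$ with
\begin{equation}\label{step}
\int_{B(o,s')}|\eta'-\eta|\leq C\E\qquad\text{and}\qquad\E(\eta',s')\leq C\big(\E/\ell^2\big)^\kappa .
\end{equation}

Take a smooth compact domain $D$ with $B(o,s-\ell)\subset D\subset B(o,s)$. Let $T(t)=\min\{1,(3t-1)_+\}$, and let $v$ be the harmonic function on $D$ which equals $T(\eta)$ on $\partial D$. Then $0\leq v\leq1$ and $\int_D|\nabla v|^2\leq9\E$.

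Lemma \ref{caccioppoli} applies to $v$ with $\zeta=(1-3\eta)_+$, and to $1-v$ with $\zeta=(3\eta-2)_+$. It bounds by $C\E$ the integral of $|v-\eta|^p+|\nabla v|^p$ over the part of $D$ where $\eta\in\{0,1\}$. The rest of $D$ has volume at most $\E$, and there we use $|\nabla v|^p\leq1+|\nabla v|^2$. Thus
\begin{equation}\label{lp}
\int_D|v-\eta|^p+|\nabla v|^p\leq C\E .
\end{equation}
Consequently the set $Z=\{x\in D:0<\eta<1\text{ or }|v-\eta|>\frac14\}$ has volume at most $C\E$. Define $\eta'=T(v)$. Since $\eta'=\eta$ on $D\setminus Z$, the first inequality in \eqref{step} holds.

Let $0\leq\varphi\leq1$ equal $1$ on $B(o,s')$ and vanish outside $B(o,s-2\ell)$, with $|\nabla\varphi|\leq1/\ell$. The function $\varphi\,(\frac14-|v-\frac12|)_+$ vanishes outside $Z$. It is at least $\frac1{12}$ on
\[
Z'=\{\tfrac13<v<\tfrac23\}\cap B(o,s')=\{0<\eta'<1\}\cap B(o,s').
\]
So Theorem \ref{sobolev} gives $|Z'|\leq C(\E/\ell^2)^\kappa$. By Lemma \ref{bochner} and \eqref{lp}, the same bound holds for $\int_{B(o,s')}|\nabla v|^{p\kappa}$. As $p\kappa>2$,
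\[
\int_{B(o,s')}|\nabla\eta'|^2=9\int_{Z'}|\nabla v|^2\leq9\int_{Z'}\big(1+|\nabla v|^{p\kappa}\big)\leq C\big(\E/\ell^2\big)^\kappa .
\]
This proves \eqref{step}.

Now iterate the construction with radii $s_k=1+2^{-k}$, starting from $\eta_0=\eta$. The numbers $\E_k=\E(\eta_k,s_k)$ satisfy $\E_{k+1}\leq C4^{\kappa k}\E_k^\kappa$. Put $b=4^{\kappa/(\kappa-1)}$ and choose $\epsilon_0$ with $C\epsilon_0^{\kappa-1}\leq1/b$. By induction $\E_k\leq b^{-k}\E_0$. Hence $\eta_k$ converges in $L^1(B(o,1))$ to a function at distance at most $C\E_0$ from $\eta$. The limit has zero gradient and takes only the values $0$ and $1$. It is constant because $B(o,1)$ is connected.
\end{proof}

\begin{Lemma}[Propagation Lemma]\label{propagation}
Let $B(o_j,R_j)$ be $\delta$-stable balls with compact closure in minimal hypersurfaces $M_j$, with $X(o_j)=0$ and $R_j\to\infty$. Suppose that
\[
|A|\leq1\ \text{ on } B(o_j,1)\qquad\text{and}\qquad h\geq-\epsilon_j\ \text{ on } B(o_j,R_j),
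\]
where $0<\epsilon_j\to0$. Then $\sup_{B(o_j,R)}|A|\to0$ for every $R>0$.
\end{Lemma}

\begin{proof}
We usually omit the index $j$. After a fixed dilation, a neighbourhood of $o$ is a graph over the ball of radius $5$ in $T_oM$, with uniform estimates. Any limit of these graphs lies in $\{x_{n+1}\geq0\}$ and contains the origin, so it is flat by the maximum principle. For $s\leq4$, let $\Sigma_s$ be the part of this graph where $r\leq s$. Then $\Sigma_s$ converges smoothly to the closed ball of radius $s$ in $\{x_{n+1}=0\}$. All the radii $K$ and $R$ below are taken larger than $10$ and independent of $j$.

Choose a smooth compact connected domain $\Omega$ with $B(o,R_j/2)\subset\Omega\subset B(o,R_j)$. Let $u$ be the capacitary potential of $\Sigma_1$ in $\Omega$. That is, $u=1$ on $\Sigma_1$, $u=0$ on $\partial\Omega$, and $u$ is harmonic in between. Set
\[
c_j=\int_\Omega|\nabla u|^2=\int_{\partial\Sigma_1}|\nabla u|,\qquad c_*=(n-2)n\omega_n .
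\]
The number $c_*$ is the capacity of the unit ball in $\R^n$. By elliptic estimates $|\nabla u|$ is uniformly bounded on $\Sigma_3\setminus\Sigma_1$, so the sequence $c_j$ is bounded. The function $U=\min\{1,r^{2-n}\}$ is superharmonic, and therefore
\[
0\leq u\leq U .
\]

If $\psi\geq0$ is of class $C^{1,1}$ on $\Omega$, then Green's formula gives
\begin{equation}\label{green}
\int_\Omega u\,(-\Delta\psi)=\int_{\partial\Sigma_1}\psi|\nabla u|-\int_{\partial\Omega}\psi|\nabla u|\leq c_j\sup_{\partial\Sigma_1}\psi .
\end{equation}
We apply this first to
\[
\psi_K(r)=\begin{cases}\dfrac{K^2}{2(n-2)}-\dfrac{r^2}{2n},& r\leq K,\\[2mm] \dfrac{K^nr^{2-n}}{n(n-2)},& r\geq K.\end{cases}
\]
By \eqref{radial}, $-\Delta\psi_K\geq\mathbf 1_{\{r<K\}}$. A direct computation gives $\int_{\{|y|<K\}}U(|y|)\,dy=c_*\psi_K(1)$ in $\R^n$. Hence
\begin{equation}\label{mass}
\int_{\Omega\cap\{r<K\}}u\leq\frac{c_j}{c_*}\int_{\{|y|<K\}}U(|y|)\,dy .
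\end{equation}

\begin{claim}\label{cl1}
For every $K$, we have $\int_{B(o,K)}\Xn^2u\to0$.
\end{claim}

The function $f=h+2\epsilon_j$ is positive and harmonic on $\Omega$, and $\sup_{\partial\Sigma_1}f\to0$. Using the concavity of the geometric mean, we get
\[
-\Delta\sqrt f=\frac{|\nabla h|^2}{4f^{3/2}},\qquad-\Delta\sqrt{f\psi_K}\geq\frac12\sqrt{\frac{f}{\psi_K}}\;\mathbf 1_{\{r<K\}} .
\]
On $B(o,K)$ we have $r<K$, so $f$ and $\psi_K$ are uniformly bounded there. Thus \eqref{green} shows that $\int_{B(o,K)}u\,(|\nabla h|^2+f^2)\to0$. The horizontal part of $\nu$ has length $|\nabla h|$, and so $|\Xn|\leq K|\nabla h|+f+2\epsilon_j$ on $B(o,K)$. Together with \eqref{mass}, this proves the claim.

\begin{claim}\label{cl2}
For every $K$, we have $\int_{B(o,K)\setminus\Sigma_1}|\Xn|\,|A|\,|\nabla u|^2\to0$.
\end{claim}

On $\Sigma_3\setminus\Sigma_1$ the integrand tends to zero uniformly. It remains to consider $O=B(o,K)\setminus\Sigma_3$. Apply Lemma \ref{caccioppoli} to $u$ on the closure of $\Omega\setminus\Sigma_1$, with $\zeta=r-1$ on $\Sigma_2\setminus\Sigma_1$ and $\zeta=1$ outside $\Sigma_2$. Then apply Lemma \ref{bochner} with a cut-off function which equals $1$ on $O$ and vanishes on $\Sigma_2$ and outside $B(o,2K)$. We obtain
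\begin{equation}\label{bounds}
\int_Ou^{p-2}|\nabla u|^2+\int_O|A|^2|\nabla u|^p+\int_O|\nabla u|^{p\kappa}\leq C(K).
\end{equation}
Consider the measure $dm=\Xn^2\,d\mathrm{vol}\leq K^2d\mathrm{vol}$ on $O$. By \eqref{split}, \eqref{bounds} and Claim \ref{cl1},
\[
\int_O|\nabla u|^pdm\leq\Big(\int_Ou^{p-2}|\nabla u|^2dm\Big)^{p/2}\Big(\int_Ou^p\,dm\Big)^{1-p/2}\longrightarrow0 .
\]
Since $p<4-p<p\kappa$ by \eqref{exponents}, interpolation with \eqref{bounds} gives $\int_O|\nabla u|^{4-p}dm\to0$. The claim now follows from
\[
\int_O|\Xn|\,|A|\,|\nabla u|^2\leq\Big(\int_O|A|^2|\nabla u|^p\Big)^{1/2}\Big(\int_O|\nabla u|^{4-p}dm\Big)^{1/2}.
\]

\begin{claim}\label{cl3}
We have $\limsup c_j\leq c_*$.
\end{claim}

On $\Omega\setminus\Sigma_1$ consider the Rellich--Pohozaev field
\[
Y=|\nabla u|^2X^\top-2\langle X^\top,\nabla u\rangle\nabla u .
\]
It satisfies $|Y|\leq r|\nabla u|^2$ and
\[
\dv Y=(n-2)|\nabla u|^2-2\Xn\,A(\nabla u,\nabla u).
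\]
If $e$ is the outward conormal of $\Sigma_1$, then $\langle Y,e\rangle=-\langle X,e\rangle|\nabla u|^2$ on $\partial\Sigma_1$. Let $0\leq\varphi\leq1$ equal $1$ on $B(o,K)$ and vanish outside $B(o,2K)$, with $|\nabla\varphi|\leq1/K$. Integrating $\dv(\varphi Y)$ and using Claim \ref{cl2}, we get
\begin{equation}\label{poho}
\int_{\partial\Sigma_1}\langle X,e\rangle|\nabla u|^2\leq(n-2)c_j+\frac1K\int_{B(o,2K)}r|\nabla u|^2+o(1).
\end{equation}

Testing the equation with $\min\{u,t\}$ shows that $\int_{\{u\leq t\}}|\nabla u|^2=tc_j$ for $0\leq t\leq1$. Also $u\leq U(s)$ wherever $r>s$. Hence
\[
\int_{B(o,2K)}r|\nabla u|^2\leq\int_0^{2K}\Big(\int_{\Omega\cap\{r>s\}}|\nabla u|^2\Big)ds\leq c_j\,(1+\log2K).
\]
On the other hand, $\langle X,e\rangle\to1$ uniformly and $|\partial\Sigma_1|\to n\omega_n$. By the Cauchy--Schwarz inequality, the left side of \eqref{poho} is at least $c_j^2/(n\omega_n)-o(1)$. Therefore $\bar c=\limsup c_j$ satisfies
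\[
\frac{\bar c^{\,2}}{n\omega_n}\leq\Big(n-2+\frac{1+\log2K}{K}\Big)\bar c .
\]
Letting $K\to\infty$ proves the claim.

\begin{claim}\label{cl4}
Let $\eta=u/U$. For every $R$ and every $\sigma\in(0,\frac12)$, we have $|\{\eta<1-\sigma\}\cap B(o,R)|\to0$.
\end{claim}

The function $\eta$ is Lipschitz, takes values in $[0,1]$, equals $1$ on $\Sigma_1$ and vanishes on $\partial\Omega$. We have
\[
|\nabla u|^2=U^2|\nabla\eta|^2+\langle\nabla U,\nabla(\eta^2U)\rangle .
\]
The distribution $-\Delta U$ is a non-negative measure, and its restriction to $\partial\Sigma_1$ has density $(n-2)|\nabla r|$. It follows that
\[
c_j\geq\int_\Omega U^2|\nabla\eta|^2+(n-2)\int_{\partial\Sigma_1}|\nabla r| .
\]
The last term tends to $c_*$, and $U\geq(2R)^{2-n}$ on $B(o,2R)$. So Claim \ref{cl3} and \eqref{mass} give
\[
\int_{B(o,2R)}|\nabla\eta|^2\to0\qquad\text{and}\qquad\big|\{\eta\geq\tfrac12\}\cap B(o,2R)\big|\leq V,
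\]
where $V$ is independent of $j$.

Divide $[1-\sigma,1]$ into $L$ intervals of equal length. The interior $(t,t+\sigma/L)$ of one of them has a preimage of volume at most $V/L$ in $B(o,2R)$. The function $\tilde\eta=\min\{1,\frac L\sigma(\eta-t)_+\}$ then satisfies
\[
\E(\tilde\eta,2R)\leq\frac{L^2}{\sigma^2}\int_{B(o,2R)}|\nabla\eta|^2+\frac VL .
\]
This tends to zero if $L=L_j$ tends to infinity slowly enough. Apply Lemma \ref{gap} after a dilation by $1/R$. The case $a=0$ is excluded for large $j$, because $\tilde\eta=1$ on $\Sigma_1$. Thus $\int_{B(o,R)}(1-\tilde\eta)\to0$. Since $\tilde\eta=0$ where $\eta<1-\sigma$, the claim is proved.

\medskip

We can now finish the proof of the lemma. Let $d=\dist(o,\cdot)$. As $r\leq d$, we have $U(d)\leq U(r)\leq1$. Claims \ref{cl3} and \ref{cl4} and inequality \eqref{mass} give, after letting $\sigma\to0$,
\[
\limsup_{j\to\infty}\int_{B(o,R)}U(d)\leq\int_{\{|y|<R\}}U(|y|)\,dy .
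\]
The difference between these two integrals is
\[
U(R)\big(|B(o,R)|-\omega_nR^n\big)+\int_0^R\big(-U'(s)\big)\big(|B(o,s)|-\omega_ns^n\big)\,ds ,
\]
and both terms are non-negative by \eqref{mono}. Hence $|B(o_j,R)|\to\omega_nR^n$ for every large $R$, and Lemma \ref{allard} applies.
\end{proof}

\section{The proof of the main theorems}\label{sec:proof}

\subsection{The $\delta$-stable case}

A point of small height need not satisfy the hypotheses of Lemma \ref{propagation}, because its curvature scale may be much smaller than its height. We find a better point by penalizing the height with the curvature scale, as in Ekeland's variational principle \cite{Ek}.

\begin{proof}[Proof of Theorem \ref{onesided}]
We may assume $R=1$. For $x\in B(o,1)$ define
\[
s(x)=\sup\big\{0<s\leq1-\dist(o,x)\;:\;|A|\leq1/s\text{ on }B(x,s)\big\}.
\]
This function is positive and $1$-Lipschitz. We first show that there is $c=c(n,\delta)>0$ such that $h(o)\leq c$ implies $s(o)\geq c$.

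If not, there is a sequence of examples with $h(o_j)\to0$ and $s(o_j)\to0$. Put $b_j=\sqrt{h(o_j)}+1/j$, and let $x_j$ minimize
\[
h+b_j\big(s+\dist(o_j,\cdot)\big)
\]
on the closure of $B(o_j,\frac12)$. Comparing with the value at $o_j$ and using $h\geq0$, we get
\[
s(x_j)+\dist(o_j,x_j)\leq\frac{h(o_j)}{b_j}+s(o_j)\longrightarrow0 .
\]
So for large $j$ the minimizing property gives
\[
h(x)\geq h(x_j)-2b_j\dist(x_j,x)\quad\text{for all }x\in B(x_j,\tfrac14).
\]
Translate $X(x_j)$ to the origin and dilate by $1/s(x_j)$. The hypotheses of Lemma \ref{propagation} then hold at $x_j$, with
\[
R_j=\min\Big\{b_j^{-1/2},\frac1{4s(x_j)}\Big\}\qquad\text{and}\qquad\epsilon_j=2b_j^{1/2}.
\]
In the original scale, the lemma implies that $|A|\leq1/(2s(x_j))$ on $B(x_j,2s(x_j))$ for large $j$. This contradicts the definition of $s(x_j)$.

Thus, if $h(o)\leq c$, a neighbourhood of $o$ of definite size is a graph with uniform estimates. On it $h$ is non-negative and harmonic. The Harnack inequality and interior estimates give $|\nabla h|+|\nabla^2h|\leq Ch(o)$ on $B(o,\epsilon)$ for small $\epsilon$. Finally, $|\nabla^2h|=(1-|\nabla h|^2)^{1/2}|A|$, and $|\nabla h|\leq\frac12$ if $h(o)\leq\epsilon$ and $\epsilon$ is small. The estimate follows.
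\end{proof}

The next theorem contains the last assertion of Theorem \ref{main}.

\begin{Theorem}\label{bernstein}
Let $M$ be a complete, connected, two-sided, $\delta$-stable minimal hypersurface, and let $\epsilon$ be as in Theorem \ref{onesided}. If $h\geq-\frac\epsilon2r-\Lambda$ on $M$ for some constant $\Lambda$, then $X(M)$ is a hyperplane.
\end{Theorem}

\begin{proof}
Fix $o\in M$. The function $h+\frac\epsilon2(R+r(o))+\Lambda$ is non-negative on $B(o,R)$, and its value at $o$ is at most $\epsilon R$ when $R$ is large. Theorem \ref{onesided}, applied to a vertical translate of $M$, gives $|A|(o)\leq C/R$. Letting $R\to\infty$ we conclude that $A\equiv0$.
\end{proof}

\subsection{The case of finite $\delta$-index}

In this subsection $M$ is complete, connected, two-sided and of finite $\delta$-index. Then $M$ is $\delta$-stable outside a compact set. Indeed, otherwise there would be infinitely many functions with disjoint supports on which $Q_\delta$ is negative.

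We start by counting the ends. The argument is that of H.-D. Cao, Y. Shen and S. Zhu \cite{CSZ} and of P. Li and J. Wang \cite{LW}, with the exponent $p$ in place of $2$.

\begin{Lemma}\label{ends}
$M$ has finitely many ends.
\end{Lemma}

\begin{proof}
Fix $o\in M$ and assume $X(o)=0$. Choose $R_1$ so that $M$ is $\delta$-stable outside the closure of $B(o,R_1-2)$. Let $\mathcal H$ be the vector space of harmonic functions $v$ on $M$ such that $K^{-2}\int_{B(o,K)}|\nabla v|^p\to0$ as $K\to\infty$.

For $v\in\mathcal H$, apply Lemma \ref{bochner} with a cut-off function which equals $1$ on $B(o,K)\setminus B(o,R_1)$ and vanishes on $B(o,R_1-1)$ and outside $B(o,2K)$. Letting $K\to\infty$, we obtain
\[
\|\nabla v\|_{L^{p\kappa}(M\setminus B(o,R_1))}\leq C\|\nabla v\|_{L^p(B(o,R_1))}.
\]
So the right side defines a norm on $\mathcal H/\R$, and this norm controls $\|\nabla v\|_{L^p(B(o,R_1+1))}$. By interior estimates for harmonic functions, its unit ball is totally bounded. Hence $\mathcal H$ has finite dimension.

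Now let $E_1,\dots,E_k$ be unbounded components of the complement of a smooth compact domain. Let $\chi_i:M\to[0,1]$ be smooth and equal to $\mathbf 1_{E_i}$ outside a compact set. On a large smooth compact domain $D$, let $v$ be harmonic with $v=\chi_i$ on $\partial D$. By Dirichlet's principle and Theorem \ref{sobolev}, $v-\chi_i$ is bounded in $L^{2\kappa}(D)$ independently of $D$. Lemma \ref{caccioppoli} applies to $v$ with $\zeta=1-\chi_i$ and to $1-v$ with $\zeta=\chi_i$. It gives
\[
\int_{D\cap B(o,K)}|\nabla v|^p\leq CK^{2-p}\int_M|\nabla\chi_i|^2 .
\]
Letting $D$ exhaust $M$, we obtain $v_i\in\mathcal H$ with $v_i-\chi_i\in L^{2\kappa}(M)$. Each $E_i$ has infinite volume, so $v_1,\dots,v_k$ are linearly independent. Thus $k\leq\dim\mathcal H$.
\end{proof}

In the next three lemmas $E$ is an unbounded component of the complement of a smooth compact domain. We assume that $E$ is $\delta$-stable and that $h>0$ on $\overline E$. We write $d=\dist(\cdot,\partial E)$, we let $\pi:M\to\R^n$ be the horizontal part of $X$, and we put $\rho=|\pi|$. Note that
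\begin{equation}\label{rhod}
\rho\leq d+\max_{\partial E}\rho\quad\text{on }E .
\end{equation}
A {\em sheet} over a domain $W\subset\R^n$ is a continuous map $W\to E$ which is a right inverse of $\pi$ and along which $|\nabla h|\leq\frac12$. Since $\pi$ is a local diffeomorphism where $|\nabla h|<1$, two sheets over a connected set coincide as soon as they agree at one point.

\begin{Lemma}\label{low}
The function $h$ is bounded along some divergent sequence in $\overline E$.
\end{Lemma}

\begin{proof}
Otherwise $h$ is proper on $\overline E$. Its flux $\Phi$ through the level set $E\cap\{h=t\}$ is then the same for all large regular values $t$. By the coarea formula, $\varphi_t=\min\{1,(2-h/t)_+\}$ satisfies $\int_E|\nabla\varphi_t|^2=\Phi/t$. Multiply $\varphi_t$ by a fixed cut-off function which vanishes near $\partial E$ and equals $1$ outside a compact subset of $\overline E$. Applying Theorem \ref{sobolev} and letting $t\to\infty$, we find that $E$ has finite volume. This contradicts \eqref{mono}.
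\end{proof}

\begin{Lemma}\label{annulus}
For every $\Lambda>0$ there is $R_0>0$ with the following property. If $x\in E$ satisfies $h(x)\leq\Lambda$ and $d(x)\geq R_0$, then $\rho(x)\geq d(x)/2$, and $x$ lies on a sheet over $\{\rho(x)/4<|y|<4\rho(x)\}$ on which
\begin{equation}\label{decay}
h\leq C\Lambda\qquad\text{and}\qquad|A|\leq C\Lambda/\rho^2 .
\end{equation}
\end{Lemma}

\begin{proof}
It suffices to prove the conclusion for all large $i$, for any sequence with $h(x_i)\leq\Lambda$ and $d(x_i)\to\infty$. Dilate by $1/d(x_i)$. In the new scale $d(x_i)=1$ and $h(x_i)\to0$, and \eqref{rhod} reads $\rho\leq d+o(1)$.

Fix $a,L>0$, and consider a path in $E\cap\{d\geq a\}$ which starts at $x_i$ and has length at most $L$. By Theorem \ref{onesided}, $|\nabla\log h|\leq C/a$ along the path as long as $h\leq\epsilon a$. So for large $i$ we have, on the whole path,
\begin{equation}\label{path}
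h+|\nabla h|+|A|\leq C(a,L)\,h(x_i).
\end{equation}

We apply this first to the initial part, of length $1-a$, of a minimizing geodesic from $x_i$ to $\partial E$. By \eqref{path}, its image in $\R^{n+1}$ becomes straight and horizontal. Its final point has $\rho\leq a+o(1)$, so $\rho(x_i)\geq1-2a-o(1)$. Since $a$ is arbitrary, $\rho(x_i)\to1$.

Next let $W=\{\frac15\leq|y|\leq5\}$. For fixed $L$ and large $i$, every path in $W$ of length at most $L$ starting at $\pi(x_i)$ lifts to a path in $E$ starting at $x_i$. Indeed, as long as $|\nabla h|\leq\frac12$, the lift has length at most $2L$ and stays in $\{d\geq\frac16\}$. Then \eqref{path} makes $|\nabla h|$ much smaller than $\frac12$, and the lift continues by completeness.

After a horizontal rotation we may assume that $\pi(x_i)\in\{y_1=0\}$. Each of the two sets $W_\pm=\{y\in W:\pm y_1\geq-|y|/2\}$ is bi-Lipschitz equivalent to a convex body. Lifting the paths that correspond to segments from $\pi(x_i)$, we obtain a sheet through $x_i$ over each of them. The intersection $W_+\cap W_-$ is connected because $n\geq3$, so the two sheets agree there and define a sheet over $W$. The lengths of the paths used depend only on $n$. Thus \eqref{path} gives \eqref{decay} in the original scale.
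\end{proof}

\begin{Lemma}\label{graph}
$E$ contains a sheet over the exterior of a ball in $\R^n$, on which $h$ and $\rho^2|A|$ are bounded.
\end{Lemma}

\begin{proof}
By Lemma \ref{low} there are $\Lambda>0$ and points $x_0\in E$ with $h(x_0)\leq\Lambda/2$ and $d(x_0)$ arbitrarily large. Lemma \ref{annulus} shows that $\rho_0=\rho(x_0)$ is then arbitrarily large too. We claim that, if $\rho_0$ is large enough, then for every $t=2^k\rho_0$, $k\geq1$, there is a sheet through $x_0$ over $\{\rho_0/4<|y|<2t\}$ which satisfies \eqref{decay}. For $k=1$ this is Lemma \ref{annulus}.

Assume the claim for $t$, and let $x$ be a point of the sheet where $h$ attains its minimum over $\{|y|=t\}$. The function
\[
\beta=1-\Big(\frac{\rho_0}{2r}\Big)^{n-2}
\]
is subharmonic and smaller than $1$. Over $\{|y|=\rho_0/3\}$ we have $r\leq\rho_0/3+C\Lambda\leq\rho_0/2$, and so $\beta\leq0$ there. By the maximum principle, $h\geq h(x)\beta$ over $\{\rho_0/3\leq|y|\leq t\}$. As $\beta(x_0)\geq\frac12$, we get $h(x)\leq2h(x_0)\leq\Lambda$.

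Moreover $d(x)\geq R_0$ by \eqref{rhod}. So Lemma \ref{annulus} provides a sheet through $x$ over $\{t/4<|y|<4t\}$ which satisfies \eqref{decay} with the same constants. It agrees with the previous sheet over the connected set $\{t/4<|y|<2t\}$. This proves the claim for $2t$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (a). The ends of $M$ lie in half-spaces by Theorem \ref{anderson}. Consider the completion of $C_c^\infty(M)$ in the norm $\|\nabla\varphi\|_{L^2}$. Since $|A|\in L^n(M)$, Theorem \ref{sobolev} and Rellich's theorem show that $\varphi\mapsto|A|\varphi$ is a compact map from this space to $L^2(M)$. Hence $Q_\delta$ has finite index, and (b) holds.

Assume (b). By Lemma \ref{ends} we can choose a smooth compact domain whose complement has finitely many components, each with exactly one end and $\delta$-stable, and each with closure contained in an open half-space. Let $E$ be one of them. After a rigid motion, Lemma \ref{graph} gives a sheet $G\subset E$ over $\{|y|\geq\rho_0\}$ on which $h$ and $\rho^2|A|$ are bounded. In particular $\int_G|A|^n<\infty$. The set $G$ is closed and unbounded in $M$, and its boundary is compact. As $E$ has only one end, $E\setminus G$ has compact closure. Thus $M$ is the union of a compact set and finitely many such sheets, which proves (a).

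If all of $X(M)$ lies in one half-space, we can use that half-space for every end. The sheets are then graphs of bounded functions over exterior domains in the same hyperplane. So $X$ is proper and $X(M)$ lies in a slab. The last assertion follows from Theorem \ref{bernstein}.
\end{proof}

\end{document}
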